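\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bq}{{\dot B^{-1}_{\infty,q}}}
\newcommand{\bi}{{\dot B^{-1}_{\infty,\infty}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\JJ}{\mathcal{J}}

\begin{document}
\title[Blow-up in the mean of endpoint Besov norms]{Blow-up in the mean of endpoint critical Besov norms at a potential Navier-Stokes singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that if a strong solution of the three-dimensional Navier-Stokes equations becomes singular at a finite time $T$, then for every $q<\infty$ the average of its $\bq$ norm over $(T-\delta,T)$ tends to infinity as $\delta\to0$. This is a true limit, and it holds at the endpoint $p=\infty$ of the scale $\dot B^{-1+3/p}_{p,q}$ in which Gallagher, Koch and Planchon proved unboundedness. We also bound explicitly the number of dyadic $\delta$ for which the average lies below a given level. The proof combines a local energy estimate requiring only time integrability of the Besov norm with a quantitative $\ve$-regularity criterion in which smallness is assumed only at the final time.
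\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The blow-up problem at the endpoint of the Besov scale}
The velocity $u$ and the pressure $\pi$ of a viscous incompressible fluid filling $\R^3$ satisfy
$$
{\rm(NS)}\qquad \partial_tu+u\cdot\nabla u-\Delta u=-\nabla\pi\,,\qquad {\rm div}\,u=0\,.
$$
The scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ preserves (NS), and it preserves the norms in the chain
\begin{equation}\label{embed}
L^3\hookrightarrow\dot B^{-1+\frac3p}_{p,q}\hookrightarrow\bq\hookrightarrow\bi\qquad(3<p,q<\infty)\,.
\end{equation}
Let $X$ be one of these spaces, and suppose that $u$ ceases to be regular at a finite time $T^*$.

\medskip\noindent{\bf Question:} Must $\|u(t)\|_X$ be large near $T^*$, and if so, for how many times $t$?

\medskip
Escauriaza, Seregin and \v Sver\'ak \cite{ess} showed that the $L^3$ norm is unbounded. Gallagher, Koch and Planchon \cite{gkp} proved that
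\begin{equation}\label{gkpthm}
\limsup_{t\to T^*}\|u(t)\|_{\dot B^{-1+3/p}_{p,q}}=\infty\qquad(3<p,q<\infty)\,.
\end{equation}
The upper limit was replaced by a limit by Seregin \cite{ser} in $L^3$ and by Albritton \cite{alb} in (\ref{gkpthm}). Albritton and Barker \cite{ab} treated $q=\infty$, $p<\infty$ under an assumption on the profile at time $T^*$. Tao \cite{tao} obtained a triple logarithmic rate in $L^3$ along a sequence of times, which Liu and Meng \cite{lm} improved to a double logarithm. See also \cite{bp} for a quantitative form of Seregin's theorem, and \cite{hnnz} for Besov spaces with $p<\infty$.

For $p=\infty$, Cheskidov and Shvydkoy \cite{cs} proved regularity under a smallness condition in $B^{-1}_{\infty,\infty}$. Seregin and Zhou \cite{sz} showed that a bound in $L^\infty_t\bi$ controls the scaled local energies, and Wang and Zhang \cite{wz} allowed two components of $u$ to lie in ${\rm BMO}^{-1}$. There is a specific obstacle to a true limit at this endpoint. The proofs in \cite{ser,alb} deduce an a priori estimate from a bound at a single time, whereas Palasek \cite{pal} has constructed periodic data, bounded in ${\rm BMO}^{-1}$, which generate arbitrarily large solutions.

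In this paper we obtain a true limit for $p=\infty$ after averaging in time. Such a statement does not follow from unboundedness of the norm, since it has to be proved from information on one time scale, with no scale-invariant control at the smaller ones.

\subsection{Besov spaces, strong solutions and statement of main results}
\begin{definition}
Let $(\Delta_j)_{j\in\Z}$ be the homogeneous Littlewood-Paley operators and let $s<0$. A tempered distribution $f$ belongs to $\dot B^s_{p,q}$ if $f=\sum_j\Delta_jf$ and
$$
\|f\|_{\dot B^s_{p,q}}:=\big\|2^{js}\|\Delta_jf\|_{L^p}\big\|_{\ell^q(\Z)}<\infty\,.
$$
If $f$ is not in the space, its norm is taken to be $+\infty$.
\end{definition}

By a \emph{strong solution} we mean a solution of the Duhamel formulation of (NS) which is bounded on $\R^3\times I$ for every compact $I\subset(0,T^*)$, the time $T^*$ being maximal. The solutions considered in \cite{gkp} are of this kind, with the same $T^*$ (see \cite{alb}). We use the following classical facts (see \cite{knss,lr}). A strong solution is smooth, with bounded derivatives on compact time intervals. If $T^*<\infty$, then
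\begin{equation}\label{leray}
\|u(t)\|_{L^\infty}\geq c\,(T^*-t)^{-1/2}\,.
\end{equation}
Finally, in any ball $B$, with $\mathcal R_k$ the Riesz transforms,
\begin{equation}\label{pressure}
\pi=\mathcal R_k\mathcal R_l(1_{2B}u_ku_l)+\pi_B\,,\qquad|\nabla\pi_B(x)|\leq C\int_{\R^3\setminus2B}\frac{|u(x')|^2}{|x-x'|^4}\,dx'\,.
\end{equation}

\begin{thm}\label{main}
Let $1\leq q<\infty$, and let $u$ be a strong solution with $T^*<\infty$. Then
\begin{equation}\label{mean}
\lim_{\delta\to0}\ \frac1\delta\int_{T^*-\delta}^{T^*}\|u(t)\|_\bq\,dt=\infty\,,
\end{equation}
and there is an absolute constant $c>0$ such that, for every $A\geq2$,
\begin{equation}\label{density}
\liminf_{\delta\to0}\ \frac1\delta\,\big|\{t\in(T^*-\delta,T^*):\|u(t)\|_\bq>A\}\big|\geq cA^{-6}\,.
\end{equation}
Moreover, either $\|u(t)\|_\bq\to\infty$ as $t\to T^*$, or {\rm(\ref{mean})} and {\rm(\ref{density})} hold with the $\bi$ norm in place of the $\bq$ norm.
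\end{thm}

By (\ref{embed}), each of (\ref{mean}) and (\ref{density}) implies (\ref{gkpthm}). The limit (\ref{mean}) has a quantitative form. For integers $m$ with $4^{-m}<T^*$, set $I_m:=(T^*-4^{-m},T^*)$.

\begin{thm}\label{count}
Let $u$ and $q$ be as in Theorem~{\rm\ref{main}}, and let $1\leq r<\infty$. There is $C=C(q,r)$ such that, for every $A\geq2$, the number of $m$ satisfying
\begin{equation}\label{rmean}
\Big(\frac1{|I_m|}\int_{I_m}\|u(t)\|_\bq^r\,dt\Big)^{1/r}\leq A
\end{equation}
is at most $\exp\exp(A^C)$ if $r>1$, and at most $\exp\exp\exp(A^C)$ if $r=1$.
\end{thm}

In particular, for $r>1$ and $n$ large, the left side of (\ref{rmean}) exceeds $(\log\log n)^c$ for all but $\sqrt n$ of the integers $m\leq n$. This is a triple logarithmic rate in $|I_m|^{-1}$, valid at almost all dyadic scales.

Both theorems rest on a local statement. We write $\omega={\rm curl}\,u$, $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. We fix a radial function $0\leq\varphi\in C_c^\infty(B_1)$ of integral one, and set $\varphi_s=s^{-3}\varphi(\cdot/s)$.

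\begin{thm}\label{final}
There is an absolute constant $C_*$ with the following property. Let $K\geq2$, and let $(u,\pi)$ be a smooth solution of {\rm(NS)} in $\overline{Q_1}$ with
$$
\iint_{Q_1}\big(|u|^3+|\pi|^{3/2}\big)\leq K\,.
$$
Suppose that $|\varphi_h*\omega(\cdot,0)|\leq h$ in $B_{1/2}$ for some $0<h\leq\exp(-\exp K^{C_*})$. Then $|u(0,0)|\leq\exp(K^{C_*})$.
\end{thm}

\begin{remark}
We do not prove that $\|u(t)\|_\bq$ itself tends to infinity. The missing ingredient is a local energy bound deduced from a single time, and in view of \cite{pal} we do not expect a general bound of that kind. Nor do we claim that the towers in Theorem~{\rm\ref{count}} are optimal. The restriction $q<\infty$ should be necessary: a backward discretely self-similar singularity has been announced by Alp\"oge and Buckmaster (see the account in \cite{lr2}), and its $\bi$ norm is expected to remain bounded.
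\end{remark}

The paper is organized as follows. Section~\ref{secmain} deduces Theorems~\ref{main} and~\ref{count} from Theorem~\ref{final}. Section~\ref{secfinal} proves Theorem~\ref{final}, up to a Carleman argument which is carried out in Section~\ref{secflat}. The quoted results are stated in Appendix~\ref{appA}, and elementary facts on mollifiers are collected in Appendix~\ref{appB}.

Several ideas are borrowed. Counting scales in the final profile is Tao's \cite{tao}. Step~1 below combines the uniformly local energy method \cite{lr} with a refined Sobolev inequality, used for local energies in \cite{sz}. Bounding the total speed by the dissipation goes back to \cite{fgt}, and it was used to confine vorticity behind a moving boundary in \cite{taoloc}. Pigeonholing the dissipation is as in \cite{leiren}. Lemma~\ref{flat} is a weak form of the square function estimates of Dorronsoro \cite{dor} and Jones \cite{jones}.

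Throughout, $c$ and $C$ are positive constants, absolute unless stated otherwise, and $\MM$ is the uncentered Hardy-Littlewood maximal operator.

\section{Proof of the main theorems}\label{secmain}
\subsection{Main steps of the proof}
Set
$$
M(t):=\|u(t)\|_\bi\leq N(t):=\|u(t)\|_\bq\,.
$$
Theorems~\ref{main} and~\ref{count} will follow from the next two propositions.

\begin{prop}[Local energy from one time scale]\label{energy}
There are absolute constants $c_0\in(0,1)$ and $C_0$ with the following property. Let $u$ be a strong solution on an open time interval containing $[-4,0]$. Let $A\geq2$ and $\Lambda\geq C_0A^4$, and suppose that
$$
\big|\{t\in(-4,0):M(t)>A\}\big|\leq c_0\,,\qquad\int_{-4}^0\min\Big(\frac{M^2}\Lambda,\Lambda\Big)dt\leq c_0A^{-2}\,.
$$
Then for every $y\in\R^3$, after adding a function of time to $\pi$,
$$
\iint_{Q_1(y,0)}\big(|u|^3+|\pi|^{3/2}\big)\leq\Lambda^C\,.
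$$
\end{prop}

Let $c_1:=c_0/16$. For $u$ as in Theorem~\ref{main}, $A\geq2$ and $\Lambda\geq C_0A^4$, we call $m$ \emph{$(A,\Lambda)$-moderate} if
$$
\big|\{t\in I_m:M(t)>A\}\big|\leq c_1|I_m|\,,\qquad\int_{I_m}\min\Big(\frac{M^2}\Lambda,\Lambda\Big)dt\leq c_1A^{-2}|I_m|\,.
$$

\begin{prop}[Counting moderate scales]\label{moderate}
For every $t_*\in(0,T^*)$, the number of $(A,\Lambda)$-moderate $m$ with $4^{-m}\geq4(T^*-t_*)$ is at most
$$
(1+N(t_*))^q\exp\exp(\Lambda^{C(q)})\,.
$$
\end{prop}

\subsection{[Step 1] Local energy from one time scale}
We prove Proposition~\ref{energy}. For $R>0$ and $y\in\R^3$, let
$$
w_y(x):=e^{-\sqrt{1+|x-y|^2/R^2}}\,,\quad E_y(t):=\int|u|^2w_y\,dx\,,\quad E=E(R,t):=\sup_yE_y(t)\,.
$$
Note that $E(2R,t)\leq CE(R,t)$. Let $B_i$ be the balls of radius $R$ centered at the points $x_i$ of $\frac R2\Z^3$, and set
$$
w_i:=w_y(x_i)\,,\quad e_i:=\|u\|_{L^2(3B_i)}\,,\quad f_i:=\|\nabla u\|_{L^2(3B_i)}+\frac{e_i}R\,,\quad F_y:=\sum_iw_if_i^2\,.
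$$
Then $\sum_iw_i\leq C$, $e_i^2\leq CE$ and $F_y\leq C\int|\nabla u|^2w_y+CR^{-2}E$.

We first claim that
\begin{equation}\label{L4}
\|u\|_{L^4(2B_i)}^2\leq CMf_i\,.
\end{equation}
Let $G:=\MM(1_{3B_i}|\nabla u|)$. In $2B_i$ and for $s\leq R$ we have $|u-\varphi_s*u|\leq CsG$, while $|\varphi_s*u|\leq CM/s$ by (\ref{besov}). Where $G\geq M/R^2$ we take $s=(M/G)^{1/2}$. Elsewhere we take $s=R$, and use also $|\varphi_R*u|\leq CR^{-3/2}e_i$. In both cases $|u|^2\leq CM(G+R^{-5/2}e_i)$, which gives (\ref{L4}).

By (\ref{L4}) and the H\"older and Sobolev inequalities,
\begin{equation}\label{L3}
\|u\|_{L^3(2B_i)}^3\leq C\min\big(Me_if_i,(e_if_i)^{3/2}\big)\,,\qquad E_y^2\leq CR^3M^2F_y\,.
\end{equation}
The second inequality follows by summing $\|u\|_{L^2(B_i)}^2\leq CR^{3/2}Mf_i$ against $w_i$.

Now multiply (NS) by $2w_yu$ and integrate. In the pressure term, insert a partition of unity subordinate to $(B_i)$ and use (\ref{pressure}) in each $B_i$. The first part of the pressure is integrated by parts and estimated in $L^{3/2}$, and the second satisfies $|\nabla\pi_{B_i}|\leq CR^{-4}E$. We obtain
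$$
E_y'+2\int|\nabla u|^2w_y\leq CR^{-2}E+CR^{-5/2}E^{3/2}+CR^{-1}\sum_iw_i\|u\|_{L^3(2B_i)}^3\,.
$$
By (\ref{L3}) and Young's inequality,
$$
E_y'+cF_y\leq CR^{-2}E+CR^{-5/2}E^{3/2}+C\min\big(M^2R^{-2}E,R^{-4}E^3\big)\,.
$$
Fix an absolute constant $L$ such that $E(2R,t)\leq(L-1)E(R,t)$. Put $g:=\min(M^2/\Lambda,\Lambda)$ and $X_y:=E_y/(\Lambda R)$. As long as $E\leq L\Lambda R$,
\begin{equation}\label{ode}
X_y'+\frac{cF_y}{\Lambda R}\leq\frac{C\Lambda}{R^2}\big(g+\Lambda^{-1/2}\big)\,,\qquad\frac{F_y}{\Lambda R}\geq\frac{c\Lambda X_y^2}{R^2A^2}\ \ \mbox{if }M\leq A\,.
\end{equation}

If $c_0$ is small, the maximal inequality provides $t_1\in(-4,-2)$ such that, for $0<s\leq|t_1|$,
$$
\big|\{M>A\}\cap(t_1,t_1+s)\big|\leq\frac s4\,,\qquad\int_{t_1}^{t_1+s}g\leq Cc_0A^{-2}s\,.
$$
For $j\geq0$ set $s_j:=4^{-j}|t_1|$ and $R_j^2:=\kappa\Lambda s_j/A^2$, where $\kappa\in(0,1)$ is to be chosen. We show by downward induction that
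\begin{equation}\label{induc}
E(R_j,t_1+s_j)\leq\Lambda R_j\,.
\end{equation}
This holds for large $j$ because $u$ is bounded. Assume it for $j+1$, and use (\ref{ode}) with $R=R_j$ on $S_j:=[t_1+s_j/4,t_1+s_j]$. At the left endpoint, $X_y\leq L-1$ for all $y$. The integral over $S_j$ of the right side of the differential inequality is at most
$$
C\kappa^{-1}\big(c_0+C_0^{-1/2}\big)\leq\tfrac12\,,
$$
provided $c_0$ and $C_0$ are chosen after $\kappa$. By continuity, for all $y$,
\begin{equation}\label{Sj}
\sup_{S_j}X_y\leq L\,,\qquad c\int_{S_j}F_y\leq L\Lambda R_j\,.
\end{equation}
Since $M\leq A$ on a subset of $S_j$ of measure at least $s_j/2$, (\ref{ode}) and (\ref{Sj}) give $\min_{S_j}X_y^2\leq C\kappa$. We fix $\kappa$ so that $\min_{S_j}X_y\leq\frac12$. After the time of this minimum, $X_y$ increases by at most $\frac12$, and (\ref{induc}) follows.

Finally $S_0\supset[-1,0]$, and $2\leq R_0\leq2\Lambda^{1/2}$ if $C_0$ is large. For $R=R_0$, one of the balls $B_i$ contains $B_1(y)$. The proposition follows from (\ref{Sj}) with $j=0$, the bound $\|u\|_{L^3(2B_i)}^3\leq C(e_if_i)^{3/2}$, and (\ref{pressure}). \hfill$\Box$

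\subsection{[Step 2] Counting moderate scales}
We prove Proposition~\ref{moderate}, assuming Theorem~\ref{final}. Let $m$ be as in the statement, and set
$$
\lambda_m:=2^{-m-2}\,,\qquad u_m(x,t):=\lambda_mu(\lambda_mx,t_*+\lambda_m^2t)\,.
$$
Since $[t_*-4\lambda_m^2,t_*]\subset I_m$ and $|I_m|=16\lambda_m^2$, Proposition~\ref{energy} applies to $u_m$. Take $K:=\Lambda^C$ and $h:=\exp(-\exp K^{C_*})$, and apply Theorem~\ref{final} around every point. Scaling back, we find that at least one of the following holds:
$$
\|u(t_*)\|_{L^\infty}\leq\lambda_m^{-1}\exp(K^{C_*})\,,\qquad\mbox{or}\qquad(h\lambda_m)^2\|\varphi_{h\lambda_m}*\omega(t_*)\|_{L^\infty}>h^3\,.
$$
By (\ref{leray}), the first case forces
$$
c\exp(-K^{C_*})\leq2^m(T^*-t_*)^{1/2}\leq1\,,
$$
so it occurs for at most $CK^{C_*}$ values of $m$. By (\ref{besov}), the second case occurs for at most $(CN(t_*)h^{-3})^q$ values of $m$. \hfill$\Box$

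\subsection{[Step 3] Conclusion}
Let $A\geq2$ and $A':=A/c_1$. We record three sufficient conditions for $m$ to be moderate.
\begin{itemize}
\item[(a)] Let $1<r\leq2$, and suppose the mean of $M^r$ on $I_m$ is at most $A^r$. Then $m$ is $(A',A^{C(r)})$-moderate. This follows from Chebyshev's inequality and $\min(M^2/\Lambda,\Lambda)\leq M^r\Lambda^{1-r}$.
\item[(b)] Suppose the mean of $M$ on $I_m$ is at most $A$. Then $m$ is $(A',\Lambda)$-moderate for some $\Lambda$ among the first $CA^3$ powers of two exceeding $C_0A'^4$. This follows from $\sum_j\min(M^22^{-j},2^j)\leq4M$.
\item[(c)] Suppose $|\{t\in I_m:M>A\}|\leq cA^{-6}|I_m|$ with $c$ small. Then $m$ is $(A,\Lambda)$-moderate for $\Lambda=(C_0+2/c_1)A^4$. Indeed the mean of $\min(M^2/\Lambda,\Lambda)$ is at most $A^2/\Lambda+c\Lambda A^{-6}$.
\end{itemize}

If $N(t)\to\infty$, Theorem~\ref{main} is obvious. Otherwise we let $t_*\to T^*$ in Proposition~\ref{moderate}, along times at which $N$ is bounded. For each pair $(A,\Lambda)$, only finitely many $m$ are then moderate, so the hypotheses of (b) and (c) hold for only finitely many $m$. Every small interval $(T^*-\delta,T^*)$ contains some $I_m$ with $|I_m|\geq\delta/4$. Hence (\ref{mean}) and (\ref{density}) hold for $M$, and therefore for $N$. Theorem~\ref{main} is proved.

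For Theorem~\ref{count} we may assume $r\leq2$, by H\"older's inequality. Take any finite set of integers satisfying (\ref{rmean}), let $m_*$ be the largest, and choose $t_*\in I_{m_*}$ with $N(t_*)\leq A$. All the others satisfy $4^{-m}\geq4(T^*-t_*)$. The bounds follow from Proposition~\ref{moderate}, using (a) if $r>1$, and (b), where $\Lambda\leq\exp(CA^3)$, if $r=1$. \hfill$\Box$

\section{Smallness at the final time: proof of Theorem \ref{final}}\label{secfinal}
We start from a small ball in which $u$ is regular, and follow the radius $\rho(t)$ of the largest concentric ball in which $|\omega|$ is bounded by the inverse square of the distance to the boundary. The function $\rho$ has controlled total variation, so its graph is very flat near a suitable time $t_0$. Carleman estimates then carry the smallness of the final vorticity up to the point where the bound is attained at time $t_0$. This is a contradiction, unless the ball has become large at some time.

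\subsection{Localization}
After a dilation and an increase of $K$, we may assume that $K$ is as large as we wish, that $(u,\pi)$ is defined in $\overline{Q_{20}}$ with $\iint(|u|^3+|\pi|^{3/2})\leq K$, and that
$$
|\varphi_h*\omega(\cdot,0)|\leq h\ \mbox{ in }B_{10}\,,\qquad h\leq\exp(-\exp K^{17})\,.
$$
We shall prove that $|u(0,0)|\leq\exp(K^{16})$.

The ball $B_1$ contains $c\ell^{-3}$ disjoint balls of radius $\ell$. One of the corresponding cylinders with top at $t=0$ satisfies $\ell^{-2}\iint(|u|^3+|\pi|^{3/2})\leq C\ell K$, so Proposition~\ref{ckn} applies to it if $\ell=c/K$. We move the origin to its center. The solution is now defined in $\overline{Q_{19}}$, and we must estimate $u(x_*,0)$ at a point $x_*\in B_1$. Put $r_0:=K^{-2}$. The hypothesis on $\omega$ and the vorticity equation give
\begin{equation}\label{hole}
|\nabla^ju|\leq CK^{1+j}\ \ (j\leq3)\,,\qquad|\omega|\leq K^5(h+|t|)\qquad\mbox{in }\overline{Q_{r_0}}\,.
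\end{equation}
The local energy inequality gives
\begin{equation}\label{lei}
\sup_{-1\leq t\leq0}\int_{B_{15}}|u|^2+\int_{-1}^0\!\int_{B_{15}}|\nabla u|^2\leq CK\,.
\end{equation}
We set $\ve:=\exp(-K^2)$.

\begin{lemma}\label{local}
Let $b\in\{2,7\}$. There is a smooth function $0\leq\chi\leq1$, supported in $[-b-1,b+1]^3$ and equal to one in $B_b$, such that $\bar u:=\chi u$ and $Y(t):=\ve^{-10}+\|\chi\omega(t)\|_{L^2}^2$ have the following properties on $[-1,0]$.
\begin{itemize}
\item[(i)] $\|\nabla\bar u\|_{L^2}^2\leq CY$, $\ Y'\leq CY^3$, and $\int_{-\ve^{10}}^0Y\leq CK$.
\item[(ii)] $\pi=\pi_1+\pi_2$, where $\|\pi_1\|_{L^3}\leq CY$ and $\int_{-1}^0\|\pi_2\|_{C^1(B_{b-1/2})}^{3/2}\leq CK$.
\item[(iii)] If $Y\leq\lambda$ on $[t-\lambda^{-2},t]\subset[-1,0]$, then $|\nabla^ju(\cdot,t)|\leq C\lambda^{1+j}$ in $\overline{B_{b-1}}$ for $j\leq2$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{strips} in each coordinate direction, to the intervals $(b,b+1)$ and $(-b-1,-b)$. This gives six strips of width at least $\ve$, in which $|\nabla^ju|\leq C\ve^{-1-j}$ for $j\leq2$, $|x|\leq15$ and $t\in[-1,0]$. Let $\chi$ be a product of three one-dimensional cut-offs which pass from $0$ to $1$ inside these strips. Then $|\nabla^j\chi|\leq C\ve^{-j}$, and the bounds on $u$ hold wherever $0<\chi<1$.

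Estimating the curl and the divergence of $\bar u$ gives $\|\nabla\bar u\|_{L^2}^2\leq CY$, and hence $\|\nabla u\|_{L^2(\{\chi>0\})}^2\leq CY$. The field $z=\chi\omega$ satisfies
$$
\partial_tz+u\cdot\nabla z-\Delta z=z\cdot\nabla u+O(\ve^{-4})\,.
$$
Therefore
$$
\tfrac12Y'+\|\nabla z\|_{L^2}^2\leq CY^{1/2}\|z\|_{L^4}^2+CY\leq CY^{3/4}\|\nabla z\|_{L^2}^{3/2}+CY\,.
$$
Together with (\ref{lei}), this proves (i).

For (ii) take $\pi_1:=\mathcal R_k\mathcal R_l(\bar u_k\bar u_l)$. Then $\|\pi_1\|_{L^3}\leq C\|\bar u\|_{L^6}^2$, and $\pi_2$ is harmonic in $B_b$ with $\int_{-1}^0\int_{B_b}|\pi_2|^{3/2}\leq CK$.

For (iii), let $|x|\leq b-1$ and $\ell\leq1/\lambda\leq\ve^{10}$. By (i), (ii) and H\"older's inequality,
$$
\ell^{-2}\iint_{Q_\ell(x,t)}\big(|u|^3+|\pi|^{3/2}\big)\leq C(\ell\lambda)^{3/2}+C\ell K\,.
$$
Proposition~\ref{ckn} applies with $\ell=c/\lambda$.
\end{proof}

\subsection{The vorticity front}
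Set $\tau_1:=\ve^{21}$, $\tau_2:=\exp(-K^{16})$ and $\JJ:=[-\tau_1,-\tau_2]$. Define
$$
\rho(t):=\min_{|x|\leq6}\big(|x|+|\omega(x,t)|^{-1/2}\big)\,,
$$
so that
\begin{equation}\label{barrier}
|\omega(x,t)|\leq(\rho(t)-|x|)^{-2}\qquad\mbox{for }|x|<\min(\rho(t),6)\,.
\end{equation}

Suppose that $\rho(t_1)\geq6$ for some $t_1\in\JJ$. Then $|\omega(\cdot,t_1)|\leq C$ in $[-3,3]^3$, and we use Lemma~\ref{local} with $b=2$. We have $Y(t_1)\leq2\ve^{-10}$, so (i) gives $Y\leq4\ve^{-10}$ on $[t_1,0]$. Part (iii) with $\lambda=\tau_2^{-1/2}$ then gives $|u(x_*,0)|\leq\exp(K^{16})$, as required.

It remains to derive a contradiction from the assumption
\begin{equation}\label{absurd}
\rho(t)<6\qquad\mbox{for all }t\in\JJ\,.
\end{equation}
From now on Lemma~\ref{local} is used with $b=7$, and we put
$$
\Gamma(t):=\max_{0\leq j\leq2}\|\nabla^ju(t)\|_{L^\infty(B_6)}^{1/(1+j)}\,.
$$

\begin{lemma}\label{bv}
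The function $\rho$ is Lipschitz on $\JJ$, with $\rho>r_0$, and
$$
\int_\JJ\big(|\rho'|+\Gamma+Y\big)\,dt\leq CK\,.
$$
\end{lemma}

\begin{proof}
Let $t\in\JJ$. By continuity and monotonicity, there is $\lambda\geq\ve^{-10}$ with $\lambda=\max_{[t-\lambda^{-2},t]}Y$. Then $\Gamma(t)\leq C\lambda$ by (iii). Since $Y'\leq CY^3$, we have $Y\geq\lambda/2$ on an interval of length $c\lambda^{-2}$ ending where this maximum is attained. Hence
$$
\Gamma(t)\leq C\big(\MM(1_{(-\ve^{10},0)}Y^{1/2})(t)\big)^2\,.
$$
The $L^2$ boundedness of $\MM$ and (i) give $\int_\JJ(\Gamma+Y)\leq CK$.

By (\ref{absurd}), the minimum defining $\rho$ involves only points where $|\omega|>1/36$, so $\rho$ is Lipschitz. Let $\rho$ be differentiable at $t$, let $x$ be a minimizer, and put $d:=|\omega(x,t)|^{-1/2}=\rho(t)-|x|$. By (\ref{hole}), every minimizer satisfies $|x|>r_0$; in particular $\rho>r_0$. Equality holds in (\ref{barrier}) at $x$, so at this point
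$$
\big|\nabla|\omega|\big|=2d^{-3}\,,\qquad\Delta|\omega|\leq6d^{-4}+4d^{-3}r_0^{-1}\,.
$$
Also $d^{-1}\leq C\Gamma$. Since $|\omega|\leq(d/2)^{-2}$ in $B_{d/2}(x)\subset B_6$, (\ref{grad}) gives $|\nabla u(x,t)|\leq C\Gamma/d$. The vorticity equation implies
$$
\partial_t|\omega|\leq\Delta|\omega|-u\cdot\nabla|\omega|+|\nabla u||\omega|\,,
$$
and therefore
$$
\rho'(t)=-\tfrac12d^3\,\partial_t|\omega|(x,t)\geq-C\big(\Gamma(t)+r_0^{-1}\big)\,.
$$
The negative part of $\rho'$ thus has integral at most $CK$. As $0<\rho<6$, so does the positive part.
\end{proof}

Put $\theta:=K^{-6}$. For $\tau=\tau_1K^{-7i}$ with $1\leq i\leq K^{15}$, the intervals $[-20\tau,-\theta\tau]$ are disjoint and contained in $\JJ$. We fix one of them, denoted by $W$, for which
\begin{equation}\label{window}
\int_W\big(|\rho'|+\Gamma+Y\big)\,dt\leq CK^{-14}\,.
\end{equation}
Note that $\exp(-K^{16})\leq\tau\leq\exp(-K^2)$, so $\tau$ is smaller than any fixed negative power of $K$.

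\subsection{Backward uniqueness behind the front}
Let $\eta\in(0,\frac12)$ be an absolute constant, to be fixed in Section~\ref{secend}. The number $K$ is taken large after $\eta$. Set $R_0:=\rho(-\tau)$ and $w:=\eta r_0/500$.

\begin{lemma}\label{bu}
We have
$$
\int_{-4\tau}^{-\tau}\int_{|x|\leq R_0-6w}\big(|\omega|^2+|\nabla\omega|^2\big)\leq\exp\Big(-\frac{r_0w}{100\tau}\Big)\,.
$$
\end{lemma}

\begin{proof}
By (\ref{window}), $|\rho-R_0|\leq w$ on $W$. Hence $|\omega|\leq w^{-2}$ in $B_{R_0-2w}\times W$. By (\ref{mv}) and (\ref{lei}), $|u|\leq K^4$ in $B_{R_0-3w}\times W$. Proposition~\ref{serrin} at scale $\sqrt\tau$ then gives
\begin{equation}\label{crude}
|u|\leq K^4\,,\quad|\omega|\leq K^5\,,\quad|\nabla u|\leq C\tau^{-1}\,,\quad|\nabla\omega|\leq C\tau^{-3/2}
\end{equation}
in $B_{R_0-4w}\times[-18\tau,-\theta\tau]$. By (\ref{hole}), the same bounds hold in $B_{r_0}\times[-18\tau,0]$.

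Let $R_1:=R_0-5w\geq r_0/2$, and let
$$
z:=\xi_1(t)\big[\xi_2(t)\xi_3(x)+(1-\xi_2(t))\xi_4(x)\big]\omega\,,
$$
where the $\xi_i$ are standard cut-offs with the following properties:
\begin{itemize}
\item $\xi_1=1$ on $[-16\tau,-2h]$, with support in $(-17\tau,-h)$;
\item $\xi_2=1$ for $t\leq-2\theta\tau$, and $\xi_2=0$ for $t\geq-\theta\tau$;
\item $\xi_3=1$ in $B_{R_1}$, with support in $B_{R_1+w}$;
\item $\xi_4=1$ in $B_{r_0/2}$, with support in $B_{r_0}$.
\end{itemize}
By (\ref{crude}), and by (\ref{hole}) when $t\geq-2h$,
\begin{equation}\label{zeq}
|\partial_tz-\Delta z|\leq K^4|\nabla z|+C\tau^{-1}|z|+\tau^{-3}1_\Sigma\,.
\end{equation}
Here $\Sigma$ is the part of $B_6\times(-17\tau,0)$ covered by the four sets
$$
\{|x|\geq R_1\}\,,\quad\{t\leq-16\tau\}\,,\quad\{|x|\geq r_0/2,\ t\geq-2\theta\tau\}\,,\quad\{t\geq-2h\}\,.
$$

Put $s:=\theta\tau-t$ and fix $s_*\in[\tau,5\tau]$. Define $H:=R_1^2/(4s_*)$, so that $r_0^2/(80\tau)\leq H\leq9/\tau$, and
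$$
G:=\Big(\frac{s_*}s\Big)^He^{-|x|^2/4s}=\exp\Big(-H\Big[\log\frac s{s_*}+\frac{|x|^2}{R_1^2}\,\frac{s_*}s\Big]\Big)\,.
$$
Proposition~\ref{carl}, with $a=H/2$ and with $\sqrt\tau$ as the unit of time, reads
$$
\iint\widetilde G\Big(\frac H{2s\sqrt\tau}|z|^2+\frac1{\sqrt\tau}|\nabla z|^2\Big)\leq C\iint\widetilde G\,|\partial_tz-\Delta z|^2\,,\qquad\widetilde G:=Ge^{Hs/(3\sqrt\tau)}\,.
$$
The first two terms on the right of (\ref{zeq}) are absorbed by the left side.

We have $G\leq e^{-H}$ on the first three sets defining $\Sigma$. On the first this follows from $\log\varsigma+1/\varsigma\geq1$, and on the second from $s/s_*>e$. On the third,
$$
\log G\leq H\log(5/\theta)-K^2/(48\tau)\leq-H\,.
$$
The integral of $G$ over the fourth part of $\Sigma$ is at most $Ch(5/\theta)^H\leq e^{-H}$, because $h\leq\exp(-\tau^{-2})$. Hence
$$
\iint G\big(|z|^2+|\nabla z|^2\big)\leq\tau^{-7}\exp\big(6H\sqrt\tau-H\big)\,.
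$$

Let $p:=w/R_1$. If $|x|\leq R_1-w$ and $|s/s_*-1|\leq p/6$, then $G\geq e^{-H+Hp/2}$. Moreover $Hp/2\geq r_0w/(80\tau)$, which is much larger than both $H\sqrt\tau$ and $\log(1/\tau)$. Summing over $C/p$ values of $s_*$ proves the lemma.
\end{proof}

\subsection{A time at which the front is flat}
Set
$$
V_0:=K^{-13}/\tau\,,\qquad V:=\eta r_0/\tau\,.
$$
For $t\in W$ let $f(t):=\min_{t'\in W}(\rho(t')+V_0|t-t'|)$, and extend $f$ continuously by constants outside $W$. Then $f$ is $V_0$-Lipschitz, and $f\leq\rho$ on $W$. For $s>0$ define
$$
P_{t,s}(\varsigma):=f(t+\varsigma)-f(t)-\frac\varsigma s\big(f(t+s)-f(t)\big)\,,\qquad\beta(t,s):=\frac1s\sup_{|\varsigma|\leq4s}|P_{t,s}(\varsigma)|\,.
$$

\begin{lemma}\label{flat}
There is $t_0\in[-3\tau,-2\tau]$ such that $f(t_0)=\rho(t_0)$, $\ \Gamma(t_0)+Y(t_0)\leq V_0$,
$$
\Big|\int_{t_0}^tY\Big|\leq V_0|t-t_0|\quad(t\in W)\,,\qquad\sum_{j\in\Z}\beta(t_0,2^jV^{-2})^3\leq CV_0^3\,.
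$$
\end{lemma}

\begin{proof}
By (\ref{window}), $\MM(1_W(|\rho'|+\Gamma+Y))\leq V_0$ outside a set of measure $C\tau/K$. At any other point $t_0$ of $[-3\tau,-2\tau]$, the first three assertions hold.

The function $P_{t,s}$ is $2V_0$-Lipschitz and vanishes at $0$. Hence
$$
\beta(t,s)^3\leq CV_0s^{-3}\int_{-4s}^{4s}|P_{t,s}(\varsigma)|^2\,d\varsigma\,.
$$
For $|\varsigma|\leq4s$, the function $t\mapsto P_{t,s}(\varsigma)$ is the image of $f'$ under a Fourier multiplier bounded by $Cs\min(s|\xi|,(s|\xi|)^{-1})$. Plancherel's theorem gives
$$
\int_\R\sum_j\beta(t,2^jV^{-2})^3\,dt\leq CV_0\|f'\|_{L^2}^2\leq CV_0^3\tau\,.
$$
So the last assertion holds outside a set of measure $\tau/2$.
\end{proof}

\subsection{End of the proof}\label{secend}
The following statement is proved in Section~\ref{secflat}.

\begin{prop}[No contact with a flat front]\label{contact}
Given $C_1>0$, there exist $c_2>0$, $C_2\geq1$ and $D\geq1$ with the following property. Let $T\geq D$, $\ 2T\leq R\leq T^2$ and $J:=\lceil\log_2(4R)\rceil$. Let $\gamma$ be a $c_2$-Lipschitz function on $\R$ with $\gamma(0)=0$, and let $\mu_0,\dots,\mu_J\geq0$. Assume that
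$$
\sum_{j=0}^J(\beta_j+\mu_j)\leq c_2\,,\qquad\mbox{where}\quad\beta_j:=2^{-j}\sup_{|t|\leq2^{j+2}}\big|\gamma(t)-2^{-j}\gamma(2^j)t\big|\,.
$$
Put $d(x,t):=R+\gamma(t)-|x|$. Let $u$ be a smooth solution of {\rm(NS)} in $\{d>0,\ |t|\leq T\}$ such that
\begin{align}
&|\omega|\leq d^{-2}\,,\label{H1}\\
&|u|\leq C_1\big((2^{-j}\mu_j)^{1/2}+d^{-1}+|t|d^{-2}\big)\quad\mbox{if }1\leq2^j\leq d<2^{j+1}\,,\label{H2}\\
&\int_{-T}^T\int_{|x|\leq R-T/50}\big(|\omega|^2+|\nabla\omega|^2\big)\leq e^{-C_2T}\,.\label{H3}
\end{align}
Then $|\omega(x,0)|<(R-|x|)^{-2}$ whenever $|x|\leq R-D$.
\end{prop}

We apply this to $\tilde u(x,t):=V^{-1}u(x/V,t_0+t/V^2)$, with
$$
T:=V^2\tau=\eta^2r_0^2/\tau\,,\qquad R:=V\rho(t_0)\,,\qquad\gamma(t):=V\big(f(t_0+t/V^2)-f(t_0)\big)\,,
$$
and
$$
\mu_j:=2^j\|\varphi_{2^{j-1}}*U\|_{L^\infty}^2\,,\qquad U(x):=V^{-1}\bar u(x/V,t_0)\,.
$$
For large $K$ we have $T\geq D$, $\ 2T\leq R\leq T^2$ and $J\leq CK^{16}$. The Lipschitz constant of $\gamma$ is at most $\sigma:=V_0/V=K^{-11}/\eta$. By Lemma~\ref{flat}, H\"older's inequality and (\ref{h1}),
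$$
\sum_{j=0}^J\beta_j\leq CJ^{2/3}\sigma\leq CK^{-1/3}/\eta\,,\qquad\sum_j\mu_j\leq C\|\nabla U\|_{L^2}^2\leq C\sigma\,.
$$
Both sums are small. Condition (\ref{H1}) follows from (\ref{barrier}) and $f\leq\rho$.

To check (\ref{H2}), work first in the original variables. Let $B_s(x)\subset B_6$, with $s\geq1/(2V)$. By (NS) and Lemma~\ref{local},
$$
|\partial_t(\varphi_s*u)(x,t)|\leq C\big(s^{-5/2}Y^{1/2}+s^{-2}Y\big)+\|\nabla\pi_2\|_{L^\infty(B_6)}\,.
$$
For $|t-t_0|\leq\tau$, Lemma~\ref{flat} and Lemma~\ref{local}\,(ii) therefore give
$$
|\varphi_s*u(x,t)-\varphi_s*u(x,t_0)|\leq CVs^{-2}|t-t_0|+1\,.
$$
Now rescale, and take the rescaled radius to be $2^{j-1}\in(d/4,d/2]$. Since $d\leq6V$, we obtain
$$
|\varphi_{2^{j-1}}*\tilde u(x,t)|\leq(2^{-j}\mu_j)^{1/2}+C|t|d^{-2}+6d^{-1}\,.
$$
By (\ref{mv}) and (\ref{H1}), this gives (\ref{H2}) with an absolute constant $C_1$ which does not depend on $\eta$.

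This fixes $c_2$, $C_2$ and $D$, and we choose $\eta:=10^{-5}/C_2$. In the original variables the ball in (\ref{H3}) has radius $\rho(t_0)-10w\leq R_0-6w$. Moreover $r_0w/(100\tau)=2C_2T$. By Lemma~\ref{bu}, the left side of (\ref{H3}) is at most $Ve^{-2C_2T}\leq e^{-C_2T}$.

Finally, let $x$ be a minimizer for $\rho(t_0)$, and put $x_1:=Vx$. Then
$$
|{\rm curl}\,\tilde u(x_1,0)|=(R-|x_1|)^{-2}\,,\qquad R-|x_1|=V|\omega(x,t_0)|^{-1/2}\geq c/\sigma\geq D\,,
$$
where we used $\Gamma(t_0)\leq V_0$. This contradicts Proposition~\ref{contact}. So (\ref{absurd}) is false, and Theorem~\ref{final} is proved. \hfill$\Box$

\section{Propagation of smallness up to a flat front: proof of Proposition \ref{contact}}\label{secflat}
The Carleman weight must become more convex at each dyadic distance from the front, in order to compensate for the roughness of $\gamma$ and for the drift. The summability of $\beta_j+\mu_j$ ensures that its slope nevertheless changes only by a bounded factor.

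\subsection{A regularized distance}
Write $y:=R-|x|$, and set
$$
a_j:=2^{-j}\gamma(2^j)\,,\qquad b_j:=\beta_j+\mu_j+c_22^{-j/4}\,.
$$
Then $|a_j|\leq c_2$, $\ |a_{j+1}-a_j|\leq\beta_j$ and $\sum_{j\leq J}b_j\leq Cc_2$. Let $(\chi_j)_{j\geq0}$ be a standard dyadic partition of unity on $\R^2$, with $\chi_0$ supported in $\{|(y,t)|<2\}$, and $\chi_j$ supported in $\{2^{j-1}<|(y,t)|<2^{j+1}\}$ for $j\geq1$. For $|y|\leq T/10$ and $|t|\leq T$, define
$$
n(x,t):=y-\frac{t^2}T+\sum_j\chi_j(y,t)\big(a_jt-2^jb_j\big)\,.
$$
Only indices $j<J$ contribute. We also define
$$
\Omega:=\{|y|<T/10,\ |t|<T,\ n>4\}\,,\qquad\Theta(n):=\frac T{(T+n)^2}+\sum_{j=0}^J\frac{2^jb_j}{(2^j+n)^2}\,.
$$

On the support of $\chi_j$ we have $a_jt-2^j\beta_j\leq\gamma(t)$. Hence
\begin{equation}\label{nbounds}
y-\frac{t^2}T-Cc_2(1+|y|+|t|)\leq n\leq d-\frac{t^2}T-\frac{c_2}2|t|^{3/4}\,.
\end{equation}
Near a point where $\chi_j\neq0$, the sum in the definition of $n$ equals
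$$
a_jt+\sum_{|i-j|\leq1}\chi_i(y,t)\big((a_i-a_j)t-2^ib_i\big)\,.
$$
The derivatives of order $l$ of this last sum are $O(2^{(1-l)j}\sum_{|i-j|\leq1}b_i)$. At such a point $n\leq C2^j$, so $2^{-j}b_i\leq C\Theta(n)$ for $|i-j|\leq1$. The higher derivatives of $|x|$ and of $t^2/T$ are $O(1/T)$, and $1/T\leq C\Theta(n)$ in $\Omega$.

We now fix $c_2$ to be a sufficiently small absolute constant. Then $\int_0^\infty\Theta\leq2$. By (\ref{nbounds}), the closure of $\Omega$ lies in $\{y>-T/10,\ |t|<T/2\}$. In $\Omega$ we have
\begin{equation}\label{nder}
\tfrac12\leq|\nabla n|\leq2\,,\qquad|\partial_tn|\leq3\,,\qquad|\nabla_{x,t}^ln|\leq C_3\Theta(n)\quad(2\leq l\leq4)\,,
\end{equation}
and
\begin{equation}\label{theta}
c\,n^{-5/4}\leq\Theta(n)\leq1\,,\qquad|\Theta'(n)|+|\Theta''(n)|\leq C\Theta(n)\,.
\end{equation}
From here on, constants may depend on $C_1$.

Let $(x,t)\in\Omega$ and $d=d(x,t)$. By (\ref{nbounds}), $d\geq n>4$ and $|t|\leq Cd^{4/3}$. Thus (\ref{H2}) gives
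$$
|u(x,t)|^2\leq C\big(2^{-j}\mu_j+d^{-4/3}\big)\leq C\Theta(n)\,.
$$
Every $(x',t')$ with $|x'-x|\leq(d+1)/2$ and $|t'-t|\leq1$ satisfies $d(x',t')\geq d/4$. By (\ref{H1}) and (\ref{H2}), $|u|+|\omega|\leq C$ at all these points. Proposition~\ref{serrin} bounds the spatial derivatives of $u(\cdot,t)$ in $B_{d/2}(x)$, and (\ref{grad}) then gives $|\nabla u(x,t)|\leq C/d$. In summary,
\begin{equation}\label{coef}
|u|^2+|\nabla u|^2+n^{-2}\leq C\Theta(n)\,,\qquad|\omega|+|\nabla\omega|\leq C\qquad\mbox{in }\Omega\,.
\end{equation}

\subsection{A Carleman estimate}
Let $\alpha:=8C_3+2$, and define $\Psi$ by $\Psi(0)=0$ and $\Psi'(n)=\exp(\alpha\int_0^n\Theta)$. Then $1\leq\Psi'\leq C$ and $\Psi''=\alpha\Theta\Psi'$. Put $\phi:=k\Psi(n(x,t))$.

\begin{lemma}\label{lateral}
There are $k_0$ and $C$ such that, for all $k\geq k_0$ and $z\in C_c^\infty(\Omega)$,
$$
\iint\Theta(n)\big(k^3|z|^2+k|\nabla z|^2\big)e^{2\phi}\leq C\iint|\partial_tz-\Delta z|^2e^{2\phi}\,.
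$$
\end{lemma}

\begin{proof}
Let $v:=e^\phi z$. Then $e^\phi(\partial_t-\Delta)z=\mathsf Sv+\mathsf Av$, where
$$
\mathsf S:=-\Delta-|\nabla\phi|^2-\partial_t\phi\,,\qquad\mathsf A:=\partial_t+2\nabla\phi\cdot\nabla+\Delta\phi
$$
are symmetric and antisymmetric respectively. Computing their commutator, we find
\begin{multline*}
\|\mathsf Sv+\mathsf Av\|_{L^2}^2\geq\|\mathsf Sv\|_{L^2}^2+4\iint\nabla^2\phi(\nabla v,\nabla v)\\
+\iint\big(4\nabla^2\phi(\nabla\phi,\nabla\phi)+4\nabla\phi\cdot\nabla\partial_t\phi+\partial_t^2\phi-\Delta^2\phi\big)|v|^2\,.
\end{multline*}
Put $\vartheta:=k\Psi'(n)\Theta(n)$, so that $\nabla^2\phi=\alpha\vartheta\,\nabla n\otimes\nabla n+k\Psi'\nabla^2n$. By (\ref{nder}),
$$
\nabla^2\phi\geq-C_3\vartheta\,{\rm Id}\,,\qquad4\nabla^2\phi(\nabla\phi,\nabla\phi)\geq(\alpha-4C_3)\vartheta|\nabla\phi|^2\,.
$$
By (\ref{nder}) and (\ref{theta}), the other three coefficients of $|v|^2$ are $O(k^2\Theta)$. An integration by parts gives
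$$
\iint\vartheta|\nabla v|^2=\iint\vartheta\,v\cdot\mathsf Sv+\iint\big(\vartheta|\nabla\phi|^2+\vartheta\,\partial_t\phi+\tfrac12\Delta\vartheta\big)|v|^2\,.
$$
Since $\vartheta^2\leq Ck^2\Theta$, it follows that
$$
(4C_3+1)\iint\vartheta|\nabla v|^2\leq\|\mathsf Sv\|_{L^2}^2+\iint\big((4C_3+1)\vartheta|\nabla\phi|^2+Ck^2\Theta\big)|v|^2\,.
$$
Combining these inequalities with the choice of $\alpha$, we get
$$
\|\mathsf Sv+\mathsf Av\|_{L^2}^2\geq\iint\Big(\vartheta|\nabla v|^2+\big(\vartheta|\nabla\phi|^2-Ck^2\Theta\big)|v|^2\Big)\,.
$$
As $\vartheta|\nabla\phi|^2\geq k^3\Theta/4$, the lemma follows for large $k$.
\end{proof}

\subsection{Conclusion}
Suppose that $|\omega(x_1,0)|=d_1^{-2}$, where $d_1:=R-|x_1|\geq D$. Let $Z:=B_1(x_1)\times(-1,1)$. By (\ref{H1}), (\ref{H2}), Proposition~\ref{serrin} and the vorticity equation, $\omega$ is $C$-Lipschitz in $Z$. Hence
\begin{equation}\label{lower}
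\iint_Z|\omega|^2\geq c\,d_1^{-12}\,.
\end{equation}
If $d_1\geq T/40$, this contradicts (\ref{H3}) for large $D$, because $d_1\leq T^2$. We may therefore assume $d_1<T/40$. Then $y<T/20$ in $Z$, and $d_1/2\leq n\leq2d_1$ in $Z$ by (\ref{nbounds}).

Let $\bar x:=Rx_1/|x_1|$ and $\zeta:=(1+|x-\bar x|^2+t^2)^{-2}$. In $\Omega$ we have $n\leq|x-\bar x|+|t|$, so
$$
|\nabla_{x,t}\zeta|+|\nabla^2\zeta|\leq C\zeta/n\,.
$$
Define $z:=\theta_1(n)\theta_2(y/T)\zeta\omega$. Here $\theta_1$ is a cut-off equal to $0$ for $n\leq5$ and to $1$ for $n\geq6$, and $\theta_2$ is a cut-off equal to $1$ on $(-\infty,\frac1{20}]$ and to $0$ on $[\frac1{15},\infty)$. Then $z\in C_c^\infty(\Omega)$. By the vorticity equation and (\ref{coef}),
$$
|\partial_tz-\Delta z|\leq C\Theta^{1/2}\big(|z|+|\nabla z|\big)+C\zeta\big(|\omega|+|\nabla\omega|\big)1_{\{n\leq6\}\cup\{y\geq T/20\}}\,.
$$
Fix $k\geq\max(k_0,1)$ so large that the first term is absorbed in Lemma~\ref{lateral}. On $\{n\leq6\}$ we use (\ref{coef}) and $\iint\zeta^2\leq C$. On $\{y\geq T/20\}$ we use (\ref{H3}) and $2\phi\leq C_4kT$, where $C_4\geq1$. Taking $C_2:=C_4k$, we obtain
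$$
\iint\Theta(n)|z|^2e^{2\phi}\leq C\,,
$$
with $C$ independent of $T$, $R$ and $d_1$. In $Z$ we have $z=\zeta\omega$ and $\Theta\zeta^2e^{2\phi}\geq c\,d_1^{-10}e^{d_1}$. Together with (\ref{lower}) this gives $d_1^{-22}e^{d_1}\leq C$, which is false if $D$ is large. \hfill$\Box$

\appendix
\section{Local regularity and Carleman estimates}\label{appA}
In the first three statements, $(u,\pi)$ is a smooth solution of (NS) in $\overline{Q_1}$, and $\mathcal G:=\iint_{Q_1}(|u|^3+|\pi|^{3/2})$. They are used after translation and scaling.

\begin{prop}[\cite{ckn}; see \cite{nrs} for the derivatives]\label{ckn}
There is an absolute constant $\epsilon_0>0$ such that, if $\mathcal G\leq\epsilon_0$, then $|\nabla^ju|\leq C_j$ in $\overline{Q_{1/2}}$ for all $j\geq0$.
\end{prop}

\begin{prop}[\cite{serrin}]\label{serrin}
If $|u|+|\omega|\leq A$ in $Q_1$, then $|\nabla^ju|\leq C(j,A)$ in $\overline{Q_{1/2}}$ for all $j\geq0$.
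\end{prop}

\begin{prop}[{\cite[Theorem B]{leiren}}]\label{strips}
Let $0<r<1$ and $-1<a<b<1$. There is $C=C(r,a,b)$ such that, with $\ell:=(\mathcal G+2)^{-C(\mathcal G+1)}$, the interval $(a,b)$ contains an interval $I$ of length at least $\ell$ for which
$$
|\nabla^ju|\leq C_j\ell^{-1-j}\quad\mbox{in }Q_r\cap\{x_3\in I\}\,,\qquad j\geq0\,.
$$
\end{prop}

\begin{prop}[{\cite[Section 6]{ess}}]\label{carl}
Let $\mathsf h(s):=se^{(1-s)/3}$. There is an absolute constant $C$ such that, for all $a\geq1$ and $z\in C_c^\infty(\R^3\times(0,2))$,
$$
\iint\mathsf h^{-2a}e^{-|x|^2/4s}\Big(\frac as|z|^2+|\nabla z|^2\Big)dx\,ds\leq C\iint\mathsf h^{-2a}e^{-|x|^2/4s}|\partial_sz+\Delta z|^2\,dx\,ds\,.
$$
\end{prop}

\section{Mollifier estimates}\label{appB}
For $l\in\{0,1\}$ we have
$$
\|\nabla^l\varphi_s*\Delta_jF\|_{L^\infty}\leq Cs^{-l}\min\big(1,(2^js)^{-2}\big)\|\Delta_jF\|_{L^\infty}\,.
$$
By Young's inequality for sequences, for any $s_0>0$ and $1\leq q\leq\infty$,
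\begin{equation}\label{besov}
\Big\|\big(s^{1+l}\|\nabla^l\varphi_s*F\|_{L^\infty}\big)_{s\in s_02^\Z}\Big\|_{\ell^q}\leq C\|F\|_\bq\,.
\end{equation}
Using also Bernstein's inequality $\|\Delta_jF\|_{L^\infty}\leq C2^{j/2}\|\Delta_j\nabla F\|_{L^2}$, we get for $F\in H^1$
\begin{equation}\label{h1}
\sum_{s\in2^\Z}s\,\|\varphi_s*F\|_{L^\infty}^2\leq C\|\nabla F\|_{L^2}^2\,.
\end{equation}

Next let $u$ be smooth and divergence free in $B_d(x)$. The function $\psi(x):=\int_{|x|}^\infty r\varphi(r)\,dr$ belongs to $C_c^\infty(B_1)$, and $\partial_s\varphi_s=s\Delta\psi_s$, where $\psi_s=s^{-3}\psi(\cdot/s)$. Since $\Delta u=-{\rm curl}\,\omega$,
$$
\big|\partial_s\nabla^l(\varphi_s*u)(x)\big|\leq Cs^{-l}\sup_{B_d(x)}|\omega|\qquad(0<s\leq d,\ l\in\{0,1\})\,.
$$
For $l=0$ this gives
\begin{equation}\label{mv}
|u(x)-\varphi_d*u(x)|\leq Cd\sup_{B_d(x)}|\omega|\,.
\end{equation}
Suppose in addition that $|\omega|\leq d^{-2}$, $|u|\leq\Gamma$ and $|\nabla^2u|\leq\Gamma^3$ in $B_d(x)$, where $\Gamma\geq1/d$. Integrating the case $l=1$ from $s=(\Gamma^2d)^{-1}$ to $d$, we obtain
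\begin{equation}\label{grad}
|\nabla u(x)|\leq C\Big(s\Gamma^3+d^{-2}\log\frac ds+\frac\Gamma d\Big)\leq\frac{C\Gamma}d\,.
\end{equation}

\end{document}
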